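\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cigar}{\mathrm{Cigar}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}

\begin{document}

\begin{abstract}
We classify the complete non-compact 3d ancient Ricci flows with bounded curvature, without assuming non-collapsing or symmetry. Up to covering and scaling, a non-flat one is the round cylinder, the Bryant soliton, or a member of a family parametrized by the non-zero finite measures on the circle that are supported in a closed semicircle.

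Every such measure occurs, and it determines the flow. In particular, a 3d flying wing is determined by its angle.
\end{abstract}

\title{Classification of 3d non-compact ancient Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A Ricci flow is ancient if it exists for all sufficiently negative times. Singularity models are ancient, and so is the flow generated by a steady gradient soliton $\Ric=\nabla^2f$. Classifying ancient flows is the basic Liouville problem of the subject.

In dimension 2, the non-flat simply connected ancient flows of bounded curvature are the round sphere, the cigar, and the King--Rosenau solution \cite{Chu,DS,DHS}. In dimension 3, the answer is known for non-collapsed flows. Brendle \cite{Bre} showed that the non-compact simply connected ones are the round cylinder and the Bryant soliton, and the compact ones were classified in \cite{BDS}. The recent work on 4d steady solitons \cite{Deng,Fang} also relies on non-collapsing.

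Much less is known about collapsed flows. Lai constructed the 3d flying wings \cite{Lai1}, showed that their asymptotic sectors realize every angle in $(0,\pi)$ \cite{Lai2}, and proved that all 3d steady gradient solitons are $O(2)$-symmetric \cite{Lai3}. Whether the angle determines the wing was left open, see \cite{CLL}. The known collapsed examples are surveyed in \cite{BBLL}, where a compact pancake-like one is constructed.

In this paper we find all non-compact 3d ancient flows. Let $F=\R^2\times\R/2\pi\mathbb Z$, with the flat metric $g_F=dx^2+d\theta^2$. For a unit vector $\om\in S^1\subset\R^2$, the flow
\[
g_\om(t)=(\om^\perp\cdot dx)^2+\frac{(\om\cdot dx)^2+d\theta^2}{1+e^{2\om\cdot x+4t}}
\]
on $F$ is $\R\times\cigar$ with its axis removed. Its edge $\{\om\cdot x+2t=0\}$ moves with speed $2$. The general collapsed flow is a nonlinear superposition of these. For a non-zero finite Borel measure $\mu$ on $S^1$, put
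\[
W(x)=\int_{S^1}e^{x\cdot\om}\,d\mu(\om),\qquad \psi=\log W,\qquad a(x,t)=-\psi(x)-2t .
\]
The function $\psi$ is convex and satisfies $\Delta\psi+|\nabla\psi|^2=1$.

\begin{defn}\label{d:type}
Let $(M^3,g(t))$ be a complete, non-compact, simply connected ancient flow with $\partial_tR\ge0$. It is of \emph{type $\mu$} if an open subset of $M$ can be identified with $F$ so that the following hold.
\begin{enumerate}
\item[(a)] There are $T$ and $D,c,C_k>0$ such that $|\nabla^k(g(t)-g_F)|\le C_ke^{-ca}$ for all $k\geq0$, wherever $t\le T$ and $a\ge D$.
\item[(b)] If $t_i\to-\infty$, $a(x_i,t_i)=0$ and $\nabla\psi(x_i)\to\om\in S^1$, then $g(x_i+x,\theta,t_i+t)$ converges to $g_\om(t)$ smoothly on compact subsets of $F\times\R$.
\end{enumerate}
\end{defn}

So the flow is almost flat over the convex set $\{a>0\}$, and closes up like $\R\times\cigar$ where the boundary of this set is almost straight. Our first theorem provides exactly one such flow for each measure allowed by non-compactness.

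\begin{theorem}\label{t:family}
A flow of type $\mu$ exists if and only if $\mu$ is supported in a closed semicircle. For all sufficiently negative times it has bounded curvature, and it is unique up to an isometry that is the identity on $F$.

Let $g_\mu$ be its maximal extension with bounded curvature on compact time intervals. Then $g_\mu$ and $g_{\mu'}$ are isometric up to rescaling and time translation if and only if $\mu'=O_*(e^{\lambda+z\cdot\om}\mu)$ for some $O\in O(2)$, $z\in\R^2$ and $\lambda\in\R$.
\end{theorem}

Our second theorem is the main result. It removes the non-collapsing assumption from Brendle's classification.

\begin{theorem}\label{t:main}
Let $(M^3,g(t))$ be a complete, non-compact, simply connected, non-flat ancient Ricci flow with bounded curvature on compact time intervals. Then, up to rescaling, it is the shrinking round cylinder, the Bryant soliton, or one of the flows $g_\mu$.
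\end{theorem}

Collapsed flows with compact universal cover are not treated here. A single atom $\mu$ gives $\R\times\cigar$, and two antipodal atoms give the product of $\R$ and the King--Rosenau solution. The other measures are described by two corollaries.

\begin{cor}\label{c:sym}
Every flow in Theorem \ref{t:main} is $O(2)$-symmetric. If the support of $\mu$ has at least three points, then $g_\mu$ is a positively curved ancient flow on $\R^3$ that is not a steady soliton.
\end{cor}

\begin{cor}\label{c:wing}
For each $\alpha\in(0,\pi)$ there is, up to scaling, exactly one 3d flying wing of angle $\alpha$. It is $\mathbb Z_2\times O(2)$-symmetric, and $\mu$ consists of two atoms at angle $\pi-\alpha$. Together with the Bryant soliton and $\R\times\cigar$, these are all the non-flat simply connected 3d steady gradient solitons.
\end{cor}

The paper is organized as follows. In Section \ref{s:limit} we show that a collapsed flow converges backward in time to $F$ on an open subset. The idea of playing the growth of the distance to the edge against the length of the circles, with Perelman's estimate on a local cover, comes from Lai's work on solitons \cite{Lai1,Lai3}. See also \cite{Bam} for such covers.

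In Section \ref{s:discs} we locate the edge by the least area of a disc that spans a circle of $F$. Hamilton \cite{H99} and Perelman \cite{P3} used the first variation of such areas under the flow. The remainder term in that formula is also the second variation of the area in space. It follows that the edge moves with speed $2$ plus its curvature, up to an error of higher order.

In Section \ref{s:measure} we turn this law into a heat equation on the circle, whose initial trace is $\mu$. Measures on spheres arise in a similar way for the KPP equation \cite{HN} and, through the Hopf--Cole transform, for forced mean curvature motion \cite{MRR}.

In Section \ref{s:unique} we prove uniqueness. The harmonic map heat flow between two Ricci flows preserves $1$-Lipschitz maps if the target has non-negative curvature. Monotonicity of this kind was used for rigidity problems by Lee--Tam \cite{LT} and Lee--Wan \cite{LW}. We use it as a comparison principle and slide one flow against the other in time, in the spirit of \cite{BN,XC}. In Section \ref{s:proof} we construct the flows and prove the theorems and corollaries.

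\section{Backward limits of collapsed flows}\label{s:limit}

The main result of this section is Proposition \ref{p:chart}. We first show that the only limit of our flows that is not simply connected is a flat $\R^2\times S^1$. Then we show that a point near which the flow looks like $\R^2\times S^1$ keeps this property at all earlier times.

\subsection{Preliminaries}
We write $C,c$ for positive constants that may change from line to line, and $\Box=\partial_t-\Delta$. We call a 3d flow \emph{admissible} if it is complete and non-compact, with positive sectional curvature that is bounded on compact time intervals. Then $M\cong\R^3$, and there are no closed geodesics \cite{GM}. We will use the following facts.

\begin{enumerate}
\item[(F1)] Complete ancient 3d flows have $\Rm\ge0$ \cite{Chen}. For a complete flow on $(t_0,T]$ with $\Rm\geq0$ and bounded curvature, $(t-t_0)R$ is non-decreasing, and so is $R$ if $t_0=-\infty$ \cite{H93}. If the sectional curvature is non-negative but not positive, the universal cover splits off a line at all earlier times \cite{H86}. Complete flows of bounded curvature are determined by their initial data \cite{CZ}.
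\item[(F2)] If a possibly incomplete flow on $[-r^2,0]$ has $\Rm\ge0$, and $B_0(p,r)$ is relatively compact with volume at least $vr^3$, then $R(p,0)\le C(v)r^{-2}$ \cite[11.6]{P1}, \cite[Corollary 45.1(b)]{KL}. By volume comparison, the monotonicity of $R$ and Shi's estimates, a lower bound for the volume of one unit ball therefore gives smooth pointed compactness for all flows considered below.
\item[(F3)] If $R\le Cr^{-2}$ on $B_t(p,r)\cup B_t(q,r)$, then $-\partial_td_t(p,q)\le C'/r$ \cite[8.3(b)]{P1}.
\item[(F4)] In an admissible flow, a smooth embedded loop $\gamma$ bounds a least area disc $\Sigma$, which is immersed in its interior \cite{Mor,Gul}. With $q=|\II|^2+\Ric(\nu,\nu)\geq0$, the Gauss equation gives
\[
\partial_t\,\mathrm{Area}(\Sigma)=-2\int_\Sigma K_\Sigma-\int_\Sigma q .
\]
So the least area has time derivative at most $-4\pi+2\int_\gamma|k|$, where $k$ is the curvature of $\gamma$ \cite{H99,P3}.
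\end{enumerate}

\begin{lem}\label{l:line}
Suppose complete non-compact positively curved $3$-manifolds $(M_i,p_i)$ converge in the pointed Gromov--Hausdorff sense to a line or a half-line. Then for large $i$ every loop in $B(p_i,1)$ is contractible in $B(p_i,4)$.
\end{lem}

\begin{proof}
Let $b_i$ be a convex Busemann function with $b_i(p_i)=0$. From every point there issues a ray along which $b_i$ increases at unit rate. So a limit of the $b_i$ has the form $\pm y$ or $|y-y_0|-|y_0|$, where $y$ is the coordinate on the limit. Hence the component $S$ of $\{|b_i|\le1\}$ through $p_i$ satisfies $B(p_i,1)\subset S\subset B(p_i,4)$. We show that $S$ is simply connected.

If $\inf b_i\ge-1$, then $S=\{b_i\le 1\}$ is compact and totally convex, hence contractible \cite{CGl}. Otherwise $S\cong\Sigma\times[-1,1]$, where the closed surface $\Sigma$ is a component of $\{b_i=0\}$ \cite{GS}. It separates $M_i\cong\R^3$. The rays above show that its upper side is the unbounded one, and that its bounded side is exactly $\{b_i<0\}$. So $\{b_i\le0\}$ is compact and contractible, and $\Sigma$ is a sphere.
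\end{proof}

\begin{lem}\label{l:limits}
Let $N^3$ be a complete, non-compact, orientable ancient flow with $\partial_tR\ge0$.
\begin{enumerate}
\item Either $N\cong\R^3$, or the asymptotic cone of $N$ is one-dimensional, or $N$ is the quotient of flat $\R^3$ by a screw motion.
\item If $N$ is a smooth pointed limit of admissible flows, then it is simply connected or a flat product $\R^2\times S^1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If the soul is a point, then $N\cong\R^3$. If it is a surface, the cone is one-dimensional. If it is a circle, then $N=(\R\times\Sigma)/\mathbb Z$ with $\Sigma\cong\R^2$. In that case either $\Sigma$ has zero asymptotic volume ratio and the cone of $N$ is a half-line, or $\R\times\Sigma$ is flat by (F2) at large scales.

(2) If the cone is one-dimensional, Lemma \ref{l:line} applies to suitable rescalings of the approximating manifolds, and shows that $N$ is simply connected. If a screw motion has a non-trivial rotational part, its axis gives a non-degenerate closed geodesic. This would persist in the approximating manifolds, which is impossible.
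\end{proof}

\subsection{Thin points}
In this subsection the flow is admissible and ancient. Let $\ell(p,t)$ be the length of a shortest geodesic loop at $p$. We call $(p,t)$ \emph{$\ep$-thin} if $(M,\ell^{-2}g(t),p)$ is $\ep$-close in $C^{[1/\ep]}$, on the ball of radius $1/\ep$, to the flat $\R^2\times S^1$ with circles of length $1$. Fix a small $\ep$. At a $2\ep$-thin point the loop is unique up to orientation and varies smoothly. Let $\vartheta$ be the rotation angle of its holonomy, and let $\cA$ be the least area of a spanning disc. Let $H(p,t)$ be the distance from $p$ to the set of points that are not $\ep$-thin.

Lemma \ref{l:limits}(2) has the following consequence.
\begin{enumerate}
\item[($*$)] Consider a sequence of points that are $2\ep$-thin with $\cA/\ell^2\to\infty$, or that satisfy $R\ell^2\le\delta_i$ on $B(p,\ell/\delta_i)$ with $\delta_i\to0$. Then the points are $o(1)$-thin, and $\vartheta\to0$, $\ell/H\to0$, $\cA/\ell^2\to\infty$.
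\end{enumerate}

\begin{lem}\label{l:H}
If $p$ is $\ep$-thin, then $|\nabla^k\Rm|\le C_kH^{-2-k}$ on $B(p,H/2)$. If also $\ell\le cH$, then
\begin{equation}\label{e:fill}
\cA\le C(\ell H+\vartheta H^2).
\end{equation}
\end{lem}

\begin{proof}
For the first assertion it suffices, by (F1) and Shi's estimates, to bound $RH^2$ at all $\ep$-thin points. Suppose $H(p)=1$ and $R(p)\to\infty$ along a sequence, and let $X$ be a pointed Gromov--Hausdorff limit. By (F2), $\dim X\le2$, so $\ell\to0$ uniformly on $B(p,1)$. The local circle fibrations glue to a fibration of a connected open set $U\supset B(p,0.9)$ \cite{CG}. Its base is a non-compact surface, so the short loops have infinite order in $\pi_1(U)$. By Lemma \ref{l:line}, $\dim X=2$.

Thus for each small $\eta$, the ball $B(p,0.1)$ eventually contains $c\eta^{-2}$ points that are $\eta$-separated. Lift them to $B(\tilde p,0.1)$ in the universal cover of $U$. The orbit of each lift under its short loop moves in steps of size $o(1)$ and leaves every compact set. So $B(\tilde p,0.2)$ contains $c\eta^{-3}$ points that are $\eta$-separated. These balls therefore have a three-dimensional limit, and their volume is bounded below \cite{BGP}. This contradicts (F2).

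For \eqref{e:fill}, let $\sigma:[0,H]\to M$ be a shortest geodesic from $p$ to a point that is not $\ep$-thin. Pull the metric back by $\exp_p$ to a ball of radius $cH$. The loop at $p$ acts there as a local isometry without fixed points, and Jacobi field estimates bound its displacement. This gives $\ell(\sigma(r))\le C(\ell(p)+\vartheta(p)H)$ for $r\le cH$.

The same bound holds for all $r\le H$, because $\ell(\sigma(r))/r$ is non-increasing. Indeed, let $\gamma$ be the unit speed loop at $\sigma(r)$. The function $\frac12d^2(p,\gamma(\cdot))$ has second derivative at most $1$ in the support sense, so
\[
r\,\partial_r\ell=r\langle\sigma',\gamma'(\ell)-\gamma'(0)\rangle\le\ell .
\]
At $\sigma(H)$ we have $\cA\le C\ell^2$ by ($*$). Adding the annulus swept out by the loops along $\sigma$ proves \eqref{e:fill}.
\end{proof}

\begin{lem}\label{l:back}
There is $b_0$ with the following property. Let $(p,t_1)$ be $\ep$-thin with $\ell=1$ and $b:=\cA>b_0$. Then for all $\tau\ge0$ the point $(p,t_1-\tau)$ is $\ep$-thin, and
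\[
\ell\le2,\qquad \cA\ge\tfrac12(b+\tau),\qquad H\ge c(b+\tau)^{0.7}.
\]
\end{lem}

\begin{proof}
Here $o(1)$ refers to $b\to\infty$. Consider the maximal interval of $\tau$ on which $p$ is $\ep$-thin and $\cA\ge b\ell^2/100$. On it $p$ is $o(1)$-thin by ($*$). Over a time step of length $\ell^2$ we may replace the geodesic loop by a fixed smooth loop of total curvature $o(1)$, which changes $\cA$ by $o(\ell^2)$. So (F4) gives $\cA\ge\frac12(b+\tau)$. By \eqref{e:fill},
\begin{equation}\label{e:H}
H^{-2}\le C(\ell^2\cA^{-2}+\vartheta\cA^{-1})\le \frac{o(1)}{b+\tau}.
\end{equation}
The variation formulas for the metric and the connection, with Lemma \ref{l:H}, give
\[
0\le\partial_\tau\log\ell\le CH^{-2},\qquad|\partial_\tau\vartheta|\le C\ell H^{-3}.
\]
So $\ell\le(1+\tau/b)^{0.01}$, and $\cA/\ell^2\ge\frac b2(1+\tau/b)^{0.98}$. The interval is therefore $[0,\infty)$, and $\vartheta\to0$ as $\tau\to\infty$ by ($*$). Integrating $\partial_\tau\vartheta$ from infinity gives $\vartheta\le C(b+\tau)^{-0.49}$. Now the first inequality in \eqref{e:H} improves to $H^{-2}\le C(b+\tau)^{-1.49}$, and the lemma follows.
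\end{proof}

\begin{prop}\label{p:chart}
Suppose an admissible ancient flow is not $\kappa$-non-collapsed on all scales for any $\kappa>0$. Then, after a rescaling, an open subset of $M$ can be identified with $F$ so that $g(t)\le g_F$, and $g(t)\to g_F$ smoothly on compact sets as $t\to-\infty$.
\end{prop}

\begin{proof}
Let $U$ be the open set of points that, at some time, are $\ep$-thin with $\cA>b_0\ell^2$. It is non-empty, by the hypothesis and the second case of ($*$). Let $p\in U$. By Lemmas \ref{l:H} and \ref{l:back}, the curvature and its derivatives are $O(|t|^{-1.4})$ on $B_t(p,c|t|^{0.7})$. So $g(t)$ increases to a flat metric on $U$ as $t\to-\infty$.

On $B_t(p,|t|^{0.6})$ we have $\ell\le C|t|^{0.6}$. So by ($*$) this ball lies in $U$ for $t\ll0$, and by Lemma \ref{l:back} the limit metric is $(1+o(1))g(t)$ on it. Hence the component of $U$ through $p$ is complete in the limit metric, and it is isometric to a product $\R^2\times S^1$. Any other $p'\in U$ satisfies $d_t(p,p')=O(|t|^{0.3})$ by (F3). So $U$ is connected.
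\end{proof}

\section{Least area discs and the motion of the edge}\label{s:discs}

In this section we derive the law of motion of the edge, Lemma \ref{l:law}. We work with the ancient flows of Proposition \ref{p:chart}, for which we put $t_0=-\infty$. For the existence proof we also need the following \emph{model flows}, which start at a finite time $t_0\ll0$.

Fix a smooth convex function $\chi$ that vanishes exactly on $(-\infty,0]$, with $\chi(1)=1$. Let $2\pi\beta$ be the area of the cap $d\ge0$ of the surface of revolution $\Sigma_0=\{(d,y)\in\R\times\R^2:|y|^2+\chi(d)=1\}$. Let $\mu=\sum m_k\delta_{\om_k}$ have finitely many atoms, at least two, all in an open semicircle. Let $\Omega$ be the unbounded polygon
\[
\{x:\max_k(x\cdot\om_k+\log m_k)+2t_0+\beta\le0\},
\]
with its corners smoothed convexly in a way independent of $t_0$. Let $d$ be the signed distance to $\partial\Omega$, negative inside. The initial metric is that of the smooth convex hypersurface
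\[
M=\{(x,y)\in\R^2\times\R^2:|y|^2+\chi(d(x))=1\}.
\]
The nearest point projection of the cylinder $\{|y|=1\}=F$ to $M$ is a $1$-Lipschitz embedding. So again $F\subset M$ and $g(t)\le g_F$.

The model flow is admissible for $t>t_0$, since $M$ has points of positive curvature. It also exists for all time. Indeed, at spatial infinity it converges to $F$ or to the product of $\R$ and the immortal flow from $\Sigma_0$. By pseudolocality \cite{P1,CTY}, it has bounded geometry outside a compact set up to any finite time. Distances decrease, so (F2) then bounds the curvature on the compact set.

For both kinds of flows, let $2\pi A(x,t)$ be the least area of a disc spanning $\gamma_x=\{x\}\times S^1$. The function $A$ is $1$-Lipschitz in $x$, and it is locally Lipschitz and non-increasing in $t$. For a model flow, the $1$-Lipschitz map $(x,y)\mapsto(d(x),y)$ to $\Sigma_0$ shows that
\begin{equation}\label{e:init}
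A(x,t_0)=\beta-d(x)\ \text{ on }\Omega,\qquad A(x,t_0)\le\beta\ \text{ elsewhere}.
\end{equation}
Unless stated otherwise, the constants in Sections \ref{s:discs} and \ref{s:measure} do not depend on the flow.

\begin{lem}\label{l:flat}
There is $D_0$ such that $|\nabla^k(g-g_F)|\le C_ke^{-cA}$ wherever $A\ge D_0$.
\end{lem}

\begin{proof}
Fix a small $\ep_0$, and call $(x,t)$ \emph{regular} if $|g(t)-g_F|_{C^3}\le\ep_0$ on $B(x,10)\times S^1$. At regular points $A_t\le-1$ by (F4). Below, $o(1)$ refers to $D_0\to\infty$.

If $(x,t)$ is regular and $A(x,t)\ge D_0$, then $R=o(1)$ on $B(x,100)\times S^1$. When $t-t_0$ is large, this follows from Lemma \ref{l:limits}(2), since $\gamma_x$ is not contractible in the limit. When $t-t_0$ is bounded, the initial metrics converge to $g_F$ by \eqref{e:init}, and we use pseudolocality and uniqueness.

In the ancient case, the points of $\gamma_x$ are then $o(1)$-thin. By Lemmas \ref{l:H} and \ref{l:back},
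\begin{equation}\label{e:poly}
|\nabla^k\Rm|(\cdot,t-\tau)\le C_k(A(x,t)+\tau)^{-1.4}
\end{equation}
near $\gamma_x$. Integrating in $\tau$ gives $|g(t)-g_F|_{C^3}=o(1)$. Each $x$ is regular at very negative times, so by continuity in $t$ all points with $A\ge D_0$ are regular.

Now suppose, in either case, that all points with $A\ge D_0$ are regular up to some time. Then $R\le\delta=o(1)$ near them. Given $(x,t)$ with $A(x,t)=D_0+2L$, put $\rho(t')=L+\frac12(t-t')$. On the cone $\{|x'-x|\le\rho(t'),\ t'\le t\}$ we have $A\ge D_0+\rho$. The function
\[
B=\delta\sum_{j=1,2}\sum_\pm\exp\left(\tfrac1{20}\left(\pm(x'-x)_j-\tfrac12\rho(t')\right)\right)
\]
satisfies $\Box B\ge\delta B$ on the cone, and $B\ge R$ on its lateral boundary. Since $\Box R\le R^2$, we get $\Box(R-B)\le R(R-B)$. For a model flow, $R=0$ on the initial slice of the cone. For an ancient flow, the supremum of $R$ over the slices tends to $0$ and is integrable, by \eqref{e:poly}. So $R\le B$, and therefore $R\le C\delta e^{-c(A-D_0)}$.

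By Shi's estimates the same holds for the derivatives of the curvature. Integrating in time, using $A_t\le-1$, gives $|\nabla^k(g-g_F)|\le C_k\delta e^{-c(A-D_0)}$. As $\delta=o(1)$, this also shows that regularity on $\{A\geq D_0\}$ persists for all time in a model flow.
\end{proof}

\begin{lem}\label{l:collar}
There is $D_1$ with the following properties. Let $\Sigma$ be a least area disc spanning $\gamma_x$ at time $t$, with $A=A(x,t)\ge 2D_1$.
\begin{enumerate}
\item For some $\om\in S^1$, called the \emph{direction} of $\Sigma$, a collar of $\partial\Sigma$ is the graph of a function $u$ over $\{x+r\om:0\le r\le A-D_1\}\times S^1$, with $|\nabla^ku|\le C_ke^{-c(A-r)}$. The rest of $\Sigma$ has area at most $C$. Moreover,
\[
A(x+r\om,t)=A-r+O(e^{-c(A-r)}).
\]
\item Take a sequence of such discs with $A\to\infty$ and $t\ge t_0+1$, based at $r=A-D_1$. Then a subsequence of the flows converges to a product $\R\times\Sigma_\infty$, where $\Sigma_\infty$ is a plane with a cylindrical end, and the discs converge smoothly to a slice.
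\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $r=|x'-x|$ on $F$. For $r\le A-D_0$ the metric is $g_F+O(e^{-c(A-r)})$. Almost every slice of $\Sigma$ by a level set of $r$ is homologous to $\gamma_x$ in $F$, so $d\theta$ integrates to $2\pi$ over it. Let $m(\rho)$ be the area of $\Sigma\cap\{r\le\rho\}$. Let $\cos\phi$ be the ratio of $dr\wedge d\theta$ to the area form of $\Sigma$. The total area is $2\pi A$, so
\begin{equation}\label{e:excess}
|m(\rho)-2\pi\rho|\le C\quad(\rho\le A-D_0),\qquad\int_{\Sigma\cap\{r\le A-D_0\}}|1-\cos\phi|\le C .
\end{equation}

Consider points of a sequence of discs at which $A-r\to\infty$. Suppose first that $r$ stays bounded. The discs subconverge to an integral varifold in $F$ that is stationary away from $\gamma_x$, with $2\pi\rho\le m(\rho)\le2\pi\rho+C$. Testing with radial multiples of the field $x'-x$, which vanishes on $\gamma_x$, gives
\[
\int_{\{r\le\rho\}}\left(1+\langle\nu,\partial_\theta\rangle^2\right)=\rho\,\frac d{d\rho}\int_{\{r\le\rho\}}|\nabla^\Sigma r|^2\le\rho\,m'(\rho).
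\]
So $m(\rho)/\rho$ is non-decreasing, and hence equal to $2\pi$. The case of equality shows that the limit is one vertical half-cylinder with multiplicity one. By Allard's interior and boundary theorems \cite{All}, the convergence is smooth.

Suppose next that $r\to\infty$. By the curvature estimate for stable minimal surfaces \cite{Sch}, each sheet converges smoothly to a complete stable surface in $F$, which is totally geodesic \cite{FS}. By \eqref{e:excess} it is a vertical cylinder, tangent to $\partial_r$ and positively oriented. There is only one sheet, because $d\theta$ integrates to $2\pi$ over the slices. So for large $D_1$, the surface $\Sigma\cap\{r\le A-D_1\}$ is an annulus that is locally close to vertical cylinders.

Fix $c'<\min\{c,1\}$. We claim that $e^{c'(A-r)}|\II|\le C$ on this annulus. If not, the maximum is attained at points with $A-r\to\infty$. Write $\Sigma$ near such a point as a graph over a vertical cylinder, or half-cylinder, that is tangent to it in the mean. Divide the graph function by $|\II|$ at the point. The error in the metric is negligible after this division. In the limit we get a harmonic function on $\R\times S^1$, or on $[0,\infty)\times S^1$ with zero boundary values. Its Hessian is non-zero and grows at most like $e^{c'|r|}$. This is impossible, by Fourier expansion.

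Integrating the claim and using Schauder estimates gives the bounds for $u$. Cutting off the collar at $r$ gives the upper bound for $A(x+r\om,t)$, and the Lipschitz property gives the lower bound.

(2) The flows subconverge by (F2), and the discs subconverge by \cite{Sch} to a complete two-sided stable minimal surface. As $\Ric\ge0$, this surface is totally geodesic, and $\Ric(\nu,\nu)=0$ along it \cite{FS,SY}. So it has non-negative curvature, and no end of finite area. By (1) it consists of the cylindrical collar and a compact disc. By (F1), the universal cover of the limit flow is $\R\times\Sigma_\infty$, with the surface as a slice. Proper quotients of this product have linear volume growth. But the limit contains arbitrarily large, almost flat balls of $F$. So it is the product itself.
\end{proof}

To a least area disc we associate the number $Q=\frac1{2\pi}\int_\Sigma q\ge0$. We write $E=e^{-cA}$, with $c$ small.

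\begin{lem}\label{l:law}
Let $\Sigma$ be a least area disc at $(x,t)$ with direction $\om$, and let $A=A(x,t)$ be large.
\begin{enumerate}
\item We have $Q\le C/A$. There is a smooth function $\bar A\ge A$ near $(x,t)$, with equality at $(x,t)$, such that at this point
\[
\bar A_t=-2-Q+O(E),\quad\nabla\bar A=-\om+O(E),\quad\nabla^2\bar A=-Q\,\om^\perp\otimes\om^\perp+O(E).
\]
\item Let $\ep\in(0,c)$, $A\ge D(\ep)$, $t\ge t_0+1$ and $\eta=e^{-\ep A}$. Suppose that all least area discs at all $(x',t)$ with $|x'-x|\le1$ have direction within $\eta$ of $\om$. Then $A$ is smooth near $(x,t)$, and at this point
\[
\nabla^2A=-Q\,\om^\perp\otimes\om^\perp+O(\eta^{1/14}Q+E).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho$ be the distance to $\partial\Sigma$ in $\Sigma$.

(1) The stability inequality for $\min\{2\rho/A,1\}$ gives $Q\le C/A$, because $q$ is exponentially small where $\rho\le A/2$. For small $h=h_1\om+h_2\om^\perp$, move $\Sigma$ a distance $h_2$ along its normal geodesics. On the part $r\le1$ of the collar, interpolate between this motion and the translation by $h$. Let $2\pi\bar A(x+h,t')$ be the $g(t')$-area of the resulting disc.

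For an exact half-cylinder in $F$, the interpolation changes the area by $-2\pi h_1$. For $\Sigma$, the same is true up to a function whose first two derivatives are $O(E)$. The second variation of the normal motion is $-\int q$. The formula for $\bar A_t$ follows from (F4) and Gauss--Bonnet.

(2) Let $\Sigma'$ be a least area disc at $(x',t)$, where $|x'-x|\le\eta^{1/2}$. Let $A\to\infty$. By Lemma \ref{l:collar}(1) the two collars approach each other. So in Lemma \ref{l:collar}(2) the two discs converge to the same slice. Thus, apart from a small strip along the boundary, $\Sigma'$ is a normal graph over $\Sigma$ of a function $u$ that is uniformly small with its derivatives. We have
\begin{equation}\label{e:graph}
\Delta u+qu=O(|u|_{C^1}|u|_{C^2}),
\end{equation}
and $q\to0$ uniformly. On any bounded range of $\rho$ we have $|u|\le C\eta^{1/2}$.

We claim that $e^{-\ep\rho/4}|u|\le C\eta^{1/2}$ everywhere. If not, the maximum is attained at points with $\rho\to\infty$. Normalizing $u$ there, we obtain a non-zero harmonic function. It is defined either on $\R\times S^1$ and bounded by $e^{\ep r/4}$, or on $\Sigma_\infty$ and decaying at infinity. Both are impossible. Since $\rho\le A+C$, we conclude that $u$ and its derivatives are $O(\eta^{1/4})$. In particular $|Q'-Q|\le CA\eta^{1/4}$, where $Q'$ belongs to $\Sigma'$.

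Consider $A$ on the segment $\{x+h\om^\perp:|h|\le\eta^{1/2}\}$. By hypothesis, its derivative varies by at most $C\eta$. By (1), its second derivative is at most $-Q'/2+CE$ in the support sense. So $Q'\le C\eta^{1/2}$ for some $\Sigma'$, and hence $Q\le CA\eta^{1/4}$. Since $q\geq0$ has bounded gradient, $\sup q\le CQ^{1/3}$.

The Dirichlet Laplacian on $\Sigma$ has first eigenvalue at least $cA^{-2}$. So its inverse has norm at most $CA^3$ on uniformly local H\"older spaces. The same then holds for $\Delta+q$. Taking $x'=x$ in \eqref{e:graph}, we get $u=0$. Thus $\Sigma$ is the only least area disc at $(x,t)$, and it is non-degenerate. Least area discs at nearby points converge to it, so $A$ is smooth near $(x,t)$ by the implicit function theorem.

Finally, let $V$ be the normal component of the variation used in (1) for a unit vector $h$. Then $(\Delta+q)V=h_2q+O(E)$. Let $\zeta$ solve $(\Delta+q)\zeta=(\Delta+q)V$ with zero boundary values, so that $V-\zeta$ is the Jacobi field with the boundary values of $V$. The difference of the two second variations is
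\[
2\pi\,\nabla^2(\bar A-A)(h,h)=-\int_\Sigma\zeta\,(\Delta+q)V=O(A^3Q^{4/3}+E),
\]
after decreasing $c$. As $A^3Q^{1/3}\le\eta^{1/14}$ for large $A$, the lemma follows.
\end{proof}

\section{The measure at infinity}\label{s:measure}

In this section we show that the flows of Proposition \ref{p:chart} are of type $\mu$ for some $\mu$. Put $v=-A-2t$. Where $A$ is large, Lemma \ref{l:law}(1) gives
\begin{equation}\label{e:v}
-CE\le v_t\le C/A\ \text{ a.e.},\qquad\nabla^2v\ge-CE\ \text{ in the support sense}.
\end{equation}
In particular, for an ancient flow, $v(x,t)$ is bounded above as $t\to-\infty$ for each $x$. Fix $K\ge\max\{1000,100/c\}$.

\begin{prop}\label{p:heat}
For each ancient flow of Proposition \ref{p:chart} there is a finite measure $\mu\geq0$ on $S^1$ with the following property. Suppose $v(x_1,\cdot)\le b$ up to time $t_1$. If $r=|x-x_1|\ge r_0$ and
\[
t=t(r):=-\tfrac12(b+r+K\log r)\le t_1,
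\]
then
\begin{equation}\label{e:W}
|e^{v(x,t)}-W(x)|\le Cr^{-0.02}W(x)+Cr^{-9}e^{b+r}.
\end{equation}
For a model flow, with its own measure $\mu$, the same holds if $b=\psi(x_1)+1$ and $t\ge t_0+1$, with an additional term $o(1)W(x)$. Here $o(1)\to0$ as $t_0\to-\infty$ with $\mu$ fixed, locally uniformly in $x_1$.
\end{prop}

\begin{proof}
By translating $x$ and $t$ we may assume $x_1=0$ and $b=0$. Then $v\le|x|$. So $A\ge K\log r$ on the surface $t=t(|x|)$, and $E\le r^{-100}$ there. Put
\[
s=\frac1{2r},\qquad Z(\alpha,s)=\sqrt r\,\exp\left(v(re^{i\alpha},t(r))-r\right)\le\sqrt r.
\]

Consider first a point where $Z\ge s^{10}/4$. There $v\ge r-11\log r$ and $A\le(K+11)\log r$. On the segment from $0$ to $x$ we have $A\ge K\log r$ at time $t(r)$. So by \eqref{e:v}, $v$ is convex on this segment up to an error $r^{-90}$. If $\om$ is the direction of a least area disc at $x$, it follows that $0\ge v(0)\ge v(x)-\om\cdot x-1$. Thus the angle $\phi$ from $x$ to $\om$ satisfies
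\[
1-\cos\phi\le Cr^{-1}\log r .
\]
The same argument applies at the points within distance $1$ of $x$. So Lemma \ref{l:law}(2) applies with $\ep=0.49/(K+11)$, for which $r^{-0.49}\le\eta\le r^{-0.48}$. Hence $Z$ is smooth near our point, and the chain rule gives
\begin{align*}
Z_\alpha/Z&=r\sin\phi+O(r^{-90}),\\
Z_s/Z&=-r+2r^2(1-\cos\phi)+r^2Q(1+K/r)+O(r^{-90}),\\
Z_{\alpha\alpha}/Z&=-r\cos\phi+r^2\sin^2\phi+r^2Q\cos^2\phi+O(r^{1.966}Q+r^{-90}).
\end{align*}
Note that $2(1-\cos\phi)-\sin^2\phi=(1-\cos\phi)^2$, and that $r^2Q\le Z_s/Z+Cr\log r$. We obtain
\[
|Z_s-Z_{\alpha\alpha}|\le s^{0.03}Z_s+Cs^{-0.98}Z,\qquad Z_\alpha^2\le s^{-1.1}Z^2 .
\]

Let $G$ be a smooth convex function with $G=1$ on $[0,\frac12]$ and $G(z)=z$ for $z\ge2$. The function $\hat Z=s^{10}G(s^{-10}Z)$ is smooth for all $\alpha$, and it differs from $Z$ by $O(s^{10})$. It satisfies
\[
|\hat Z_s-\hat Z_{\alpha\alpha}|\le s^{0.03}\hat Z_s+Cs^{-0.98}\hat Z+Cs^8 .
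\]
So $\hat Z$ is a subsolution and a supersolution of two linear equations, with diffusion coefficients $(1\mp s^{0.03})^{-1}$. Let $P_\tau$ be the heat semigroup of the circle. For $s_0<s$ the maximum principle gives
\begin{equation}\label{e:sandwich}
e^{-Cs^{0.02}}P_{\tau_-}\hat Z(s_0)-Cs^9\le\hat Z(s)\le e^{Cs^{0.02}}P_{\tau_+}\hat Z(s_0)+Cs^9,
\end{equation}
where $\tau_\pm=\int_{s_0}^s(1\mp\sigma^{0.03})^{-1}d\sigma$.

Suppose the flow is ancient. The first inequality bounds $\int\hat Z(s_0)\,d\alpha$ by $C\sqrt r$. So along a sequence $s_0\to0$, the measures $\hat Z(s_0)\,d\alpha$ converge weakly to a measure $\sqrt{2\pi}\,\mu$ of mass at most $C\sqrt r$. Let $\tau=s(1+O(s^{0.03}))$. Compare the heat kernel with $e^{r(\cos(\alpha-\alpha')-1)}$, treating $|\alpha-\alpha'|^2\le100r^{-1}\log r$ and its complement separately. This gives
\begin{equation}\label{e:gauss}
\sqrt{2\pi}\,P_\tau\mu(\alpha)=(1+O(r^{-0.02}))\sqrt r\,e^{-r}W(re^{i\alpha})+O(r^{-10}).
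\end{equation}
Now \eqref{e:W} follows from \eqref{e:sandwich}.

We check that $W$ does not depend on $(x_1,b)$. For two choices, the times $t(r)$ at a distant point $x$ differ by a bounded amount. So by \eqref{e:v} the values of $v$ differ by $o(1)$. Hence the two functions satisfy
\begin{equation}\label{e:same}
W'=(1+o(1))W+o(|x|^{-1/2}e^{|x|})\qquad\text{as }|x|\to\infty .
\end{equation}
Since $\sqrt r\,e^{-r}W(re^{i\alpha})\,d\alpha\to\sqrt{2\pi}\,\mu$ weakly, this implies $\mu'=\mu$.

For a model flow, we choose $s_0$ to correspond to the time $t_0+1$. By \eqref{e:init} and \eqref{e:v}, in the original coordinates we have $v=\max_k(x\cdot\om_k+\log m_k)+o(1)$ at the relevant points. The atoms are separated, so
\[
\hat Z(s_0)=(1+o(1))\sqrt{2\pi}\,P_{s_0}(e^{x_1\cdot\om-b}\mu)+O(s_0^9).
\]
The measure here has mass at most $1$, and we conclude by \eqref{e:sandwich} and \eqref{e:gauss} as before.
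\end{proof}

\begin{prop}\label{p:type}
The measure in Proposition \ref{p:heat} is non-zero, and the flow is of type $\mu$. Moreover, there is $D_2$ such that
\begin{equation}\label{e:lower}
A\ge a-1\qquad\text{wherever }a\ge D_2 .
\end{equation}
For a model flow, \eqref{e:lower} holds for $x$ in any given bounded set, if $t_0$ is sufficiently negative.
\end{prop}

\begin{proof}
Suppose that $A(x_1,t_1)$ is large, that $v(x_1,\cdot)\le b$ up to time $t_1$, and that $v(x_1,t_1)\ge b-0.1$. Choose $r$ with $t(r)=t_1$, so that $A(x_1,t_1)-r=K\log r+O(1)$. Let $x=x_1+r\om$, where $\om$ is the direction of a least area disc at $(x_1,t_1)$. By Lemma \ref{l:collar}(1), $v(x,t_1)\ge b+r-0.2$. Since $W(x)\le e^rW(x_1)$, \eqref{e:W} gives
\begin{equation}\label{e:b}
e^b\le e^{1/2}\,W(x_1).
\end{equation}
In an ancient flow, by \eqref{e:v}, this applies at every very negative time with $b=v(x_1,t_1)+0.1$. So $\mu\ne0$, and $v(x_1,t)<\psi(x_1)+1$ for $t\ll0$. In a model flow this strict inequality holds on $[t_0,t_0+1]$. In either case, consider the first time at which $v(x_1,\cdot)=\psi(x_1)+1$. There $A=a-1$, and if $a$ is large, then \eqref{e:b} with $b=\psi(x_1)+1$ is a contradiction. This proves \eqref{e:lower}. Property (a) follows from Lemma \ref{l:flat}.

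To prove (b), translate $(x_i,t_i)$ to the origin. The translated measures are probability measures whose barycenters tend to $\om$, so they converge to $\delta_\om$. Hence $a$ converges to $a_\infty=-x\cdot\om-2t$. By (a) and (F2), a subsequence of the flows converges to an eternal flow $N$. The embeddings of $F$ converge too, since on compact sets they are almost isometric at very negative times.

Fix $(x,t)$ with $a_\infty(x,t)$ large. Define $r$ by $K\log r+1=a_\infty(x,t)$, and apply \eqref{e:W} with $x_1=x-r\om$ and $b=\psi(x_1)+1$. This is allowed by \eqref{e:lower}, and $t(r)\to t$. We find that the limit $A_\infty$ of the functions $A$ satisfies
\begin{equation}\label{e:Ainf}
A_\infty=a_\infty+O(e^{-c'a_\infty}).
\end{equation}
Let $\om'$ be the direction of a least area disc at $(x,t)$. By \eqref{e:v}, $A(x+h,t)\le A(x,t)-\om'\cdot h+CE$ for $|h|\le1$. With \eqref{e:Ainf}, this gives $|\om'-\om|\le Ce^{-c'a_\infty}+o(1)$.

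Now fix $t$, take $x=-\lambda\om$, and let $\lambda\to\infty$ slowly with $i$. Then the base points in Lemma \ref{l:collar}(2) stay in a bounded part of $F$. So up to time $t$, $N$ is the product of $\R$ and an ancient flow on a plane with a cylindrical end. This flow has bounded curvature, so it is the cigar \cite{Chu,DS,DHS}.

The limit embedding is an isometry of $F$ onto the backward limit of $\R\times\cigar$ minus its axis. So the limit metric on $F$ is $g_{\om''}(t+t')$ for some $\om''$ and $t'$. The least area discs stay bounded, so $A_\infty$ is the least area function of this metric where $a_\infty$ is large. That function is $\frac12\log(1+e^{-2x\cdot\om''-4(t+t')})$. By \eqref{e:Ainf}, $\om''=\om$ and $t'=0$.
\end{proof}

\section{Uniqueness of flows of type $\mu$}\label{s:unique}

In this section we prove that the measure determines the flow. No curvature bound is assumed in advance, and constants may depend on the flows. We increase $D$ and decrease $T$ when needed, and we put
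\[
\cD_t=\{x:a(x,t)\ge D\}\times S^1\subset M .
\]

\subsection{Global geometry}

\begin{lem}\label{l:tilt}
If $\psi(x_i)\to\infty$, then a subsequence of the probability measures $e^{x_i\cdot\om-\psi(x_i)}\mu$ converges to a measure supported on one point or on two non-antipodal points.
\end{lem}

\begin{proof}
We may assume $x_i/|x_i|\to e$. The limit is supported on the points of $\operatorname{supp}\mu$ that maximize $e\cdot\om$, and there are at most two. Suppose they are $\pm e^\perp$. Then $e\cdot\om\le0$ on $\operatorname{supp}\mu$, and we may assume $x_i\cdot e^\perp\ge0$. It follows that $x_i\cdot\om\le0$ for $\om\in\operatorname{supp}\mu$ near $-e^\perp$. So the limit has no mass at $-e^\perp$.
\end{proof}

Let $t_i\to-\infty$, and let $a(x_i,t_i)$ be bounded. By Lemma \ref{l:tilt}, $|\nabla\psi(x_i)|\ge c$. So by (a) and (F2), the flows translated by $(x_i,t_i)$ subconverge to an eternal flow, which we call an \emph{edge limit}. It contains $F$, and satisfies (a) for a measure with one atom or two non-antipodal atoms. Its set $\cD_t$ lies over a convex region that contains a sector. Along both ends of the boundary of this region we have $|\nabla\psi|\to1$. So by (b) and a diagonal argument, the edge limit converges along these ends to flows $g_\om$.

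\begin{lem}\label{l:global}
Let $M$ be of type $\mu$. There are $T$ and $L$ such that the following hold for $t\le T$.
\begin{enumerate}
\item Points of $\cD_t$ at distance at most $r$ in $M$ satisfy $|x-x'|\le C(r)$.
\item Every point of $M$ lies within distance $L$ of $\cD_t$. In particular, $M$ has uniformly bounded geometry, and $\mu$ is supported in a closed semicircle.
\item Every edge limit is diffeomorphic to $\R^3$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) At time $t-\tau$, the balls of radius $(1+\tau)/2$ around the two points lie in $F$, and their curvature is $O(e^{-c\tau})$. By (F3), the distance between the points is at most $r+C\log(1+\tau)$. For some $\tau$ depending only on $r$, one point therefore lies in the ball around the other. In particular, $\cD_t$ is closed.

(2) Suppose there are points arbitrarily far from $\cD_{t_i}$, with $t_i\to-\infty$. Take an edge limit $N$ at the nearest points of $\cD_{t_i}$. Then $N$ has points arbitrarily far from its own set $\cD_0$.

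A limit of $N$ along an end of $\partial\cD_0$ contains $(F,g_\om)$. The complement of $F$ in this limit is the image of the axis, because a Lipschitz curve cannot disconnect a $3$-manifold. So all points of that limit are within distance $D+2$ of its set $\cD_0$. Consequently the set $\{d(\cdot,\cD_0)=D+10\}\subset N$ is compact. It separates two unbounded sets, so $N$ has two ends, and splits with a compact factor. This is impossible, since $N$ contains arbitrarily large, almost flat balls of $F$.

Bounded geometry now follows from volume comparison and (F2). If $\mu$ is not supported in a closed semicircle, then $\cD_t$ is compact, and so is $M$, a contradiction.

(3) An edge limit is not flat, and its asymptotic cone is at least two-dimensional. So Lemma \ref{l:limits}(1) applies.
\end{proof}

From now on, let $(M_1,g_1(t))$ and $(M_2,g_2(t))$ be two flows of the same type $\mu$.

\begin{lem}\label{l:start}
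For each $t\le T$ there is a smooth map $(M_1,g_1(t))\to(M_2,g_2(t))$ that is the identity on $\{a\ge D+1\}\times S^1$, and whose derivatives are bounded independently of $t$.
\end{lem}

\begin{proof}
We use Lemma \ref{l:global}. By (2), (3) and compactness, for each $r$ and all $t\ll0$, a ball of radius $r$ centered outside $\cD_t$ in $M_2$ is contractible within a ball of radius $C(r)$. Take a fine triangulation of $M_1$ with bounded geometry. Use the identity on the simplices contained in $\cD_t$. Send every other vertex to a nearest point of $\cD_t$, regarded as a point of $M_2$. By (1) and (2), adjacent vertices have images at bounded distance. Extend over the skeleta, and smooth the result.
\end{proof}

\subsection{Sliding}
Let $\Psi$ solve the harmonic map heat flow from $(M_1,g_1(t))$ to $(M_2,g_2(t+\sigma(t)))$. By bounded geometry, the solution exists as long as its gradient is bounded and both times are at most $T$. Choose orthonormal frames with $d\Psi(e_k)=\lambda_kf_k$ and $\lambda_1\ge\lambda_2\ge\lambda_3\ge0$. In the Bochner formula, the Ricci curvature of $g_1$ cancels against $\partial_tg_1$. For $S=g_1-\Psi^*g_2$ we obtain, in Uhlenbeck's gauge,
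\begin{equation}\label{e:bochner}
\Box S(V,V)=2|\nabla d\Psi(V,\cdot)|^2+2\sum_k(1+\sigma'-\lambda_k^2)\,\Rm_2(d\Psi V,f_k,f_k,d\Psi V).
\end{equation}
Here $\Rm_2(X,Y,Y,X)\ge0$. Thus $\lambda_1^2$ is a subsolution of the heat equation as long as $\lambda_1^2\le1+\sigma'$.

Fix $c_1<\min\{c,1\}$, with $c$ as in (a). Define $w$ on $M_1$ by $w=e^{-c_1a}$ on $\cD_t$ and $w=e^{-c_1D}$ elsewhere. Since $\Delta\psi+|\nabla\psi|^2=1$, we have $\Box w\ge\frac12c_1w$ in the interior of $\cD_t$. So $w$, being a minimum of supersolutions, is a supersolution on $M_1$. Every point is within bounded distance of $\cD_t$. So by the lower bound for the heat kernel, the heat flow of $w(t-1)$ is at most $(1-c')w(t)$ at time $t$. Consequently there are $C_0,\eta>0$ such that the heat flow of $w(t_0)$ is at most $C_0e^{-\eta(t-t_0)}$.

The next two lemmas show that any excess in the Lipschitz constant can be traded for a proportional time shift, and that this does not move the flat region.

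\begin{lem}\label{l:trade}
Suppose $\Psi(t_0)$ has bounded derivatives and $\lambda_1^2\le1+\ep w$, where $\ep>0$ is arbitrary. Let $\sigma(t_0)\ge0$ and $\sigma'=2C_0\ep e^{-\eta(t-t_0)}$. Then $\Psi$ exists while $t+\sigma\le T$, and
\[
\lambda_1^2\le1+C_0\ep e^{-\eta(t-t_0)} .
\]
\end{lem}

\begin{proof}
As long as $\lambda_1^2\le1+\sigma'$, the maximum principle gives the stated bound, which is strictly stronger.
\end{proof}

\begin{lem}\label{l:disp}
Given $\Lambda\ge1$ and $\bar s$, there are $D_3,c_2,C$ with the following property. Let $\Psi$ be defined on $[t_0,t_1]$, with $\lambda_1\le\Lambda$ and $0\le\sigma\le\bar s$. Let $p\in F$ satisfy $a(p,t_1)\ge D_3$. Suppose $d_F(\Psi(p',t_0),p')\le\ep_0\le0.1$ whenever $a(p',t_0)\ge\frac12a(p,t_0)$. Then
\[
d_F(\Psi(p,t_1),p)\le2\ep_0+Ce^{-c_2a(p,t_1)} .
\]
\end{lem}

\begin{proof}
Write $\alpha(t)=a(p,t)$, and consider the shrinking region $|x-x(p)|\le\alpha/(10\Lambda)$ of $F$. As long as $p$ is displaced by at most $1$, the region is mapped into the part of $F$ where $a\ge\alpha/2$. So $u=\Psi-\mathrm{id}$ has a continuous lift to $\R^3$, which is small at time $t_0$. It satisfies $|u|\le C\alpha$, and $|\Box u|\le Ce^{-c\alpha/2}$ by (a). For small $\delta=\delta(\Lambda)$ and large $C'$ and $D_3$, the function
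\[
\ep_0+C'e^{-c\alpha/2}+C'\sum_{j=1,2}\sum_\pm\exp\left(\delta\left(\pm(x-x(p))_j-\frac{\alpha}{20\Lambda}\right)\right)
\]
is a barrier for each component of $\pm u$, because $\alpha'=-2$. Evaluating it at $p$ gives the estimate. In particular, the displacement of $p$ stays below $1$.
\end{proof}

Call $s\ge0$ \emph{good} if there is an ancient $1$-Lipschitz solution $\Psi$ with $\sigma\equiv s$, such that $d_F(\Psi(p,t),p)\to0$ uniformly as $a(p,t)\to\infty$. Letting $t_0\to-\infty$ in Lemma \ref{l:disp}, we see that then
\begin{equation}\label{e:disp}
d_F(\Psi(p,t),p)\le Ce^{-c_2a(p,t)}\qquad\text{where }a\ge D_3,
\end{equation}
with constants that depend only on an upper bound for $s$. So the set of good $s$ is closed.

\begin{lem}\label{l:slide}
The number $0$ is good.
\end{lem}

\begin{proof}
The maps of Lemma \ref{l:start} satisfy $\lambda_1^2\le1+\ep w$ for some fixed $\ep$. Start Lemma \ref{l:trade} from them at times $t_0\to-\infty$, and pass to a limit. By Lemma \ref{l:disp}, the number $2C_0\ep/\eta$ is good. Let $s$ be the smallest good number, with solution $\Psi$, and suppose $s>0$. Put $\ep'=\eta/(4C_0)$.

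We claim that for some $\delta\in(0,s)$ and all $t\ll0$,
\begin{equation}\label{e:claim}
\Psi(t)^*g_2(t+s-\delta)\le(1+\ep'\delta w)\,g_1(t).
\end{equation}
Granting this, we start Lemma \ref{l:trade} from $\Psi(t_0)$, with $\sigma(t_0)=s-\delta$ and $\ep=\ep'\delta$, and let $t_0\to-\infty$. It follows as before that $s-\delta/2$ is good, a contradiction.

Suppose \eqref{e:claim} fails for unit vectors $V_i$ at points $(p_i,t_i)$, with $t_i\to-\infty$ and $\delta_i\to0$. Then $|d\Psi V_i|\to1$. Also, $2\Ric_2(d\Psi V_i,d\Psi V_i)\ge\ep'w(p_i,t_i)$ at some time within $\delta_i$ of $t_i+s$. By (a), \eqref{e:disp} and $c_1<c$, the numbers $w(p_i,t_i)$ are bounded below. So we can pass to edge limits $N_1,N_2$, using the same translations for both. We obtain an ancient $1$-Lipschitz solution $\Psi:N_1\to N_2$ with $\sigma\equiv s$ that satisfies \eqref{e:disp}. At time $0$ there is a vector $V$ with $S(V,V)=0$ and $\Ric_2(d\Psi V,d\Psi V)>0$.

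Both $S$ and the right side of \eqref{e:bochner} are non-negative. By the strong maximum principle \cite{H86}, the rank of $S$ is constant in space and non-decreasing in time. It is also lower semicontinuous, so it is constant on a short time interval ending at $0$. There the kernel of $S$ is parallel, and the right side of \eqref{e:bochner} vanishes on it. So $\Psi$ is isometric and totally geodesic on the leaves of the kernel. Moreover, the sectional curvature of $f_j\wedge f_k$ vanishes whenever $\lambda_j=1>\lambda_k$.

Since $\Ric_2(d\Psi V,d\Psi V)>0$, the kernel has dimension $2$ or $3$. In both cases these properties give $R_2(\Psi(p),s)=R_1(p,0)$ for all $p\in N_1$. Now let $p$ go to infinity along a level set $\{a(\cdot,0)=a_0\}$, with $a_0$ large. Both flows converge to the same $g_\om$, whose scalar curvature is $4/(1+e^{2a})$. By \eqref{e:disp}, the identity becomes $a_0=a_0-2s+O(e^{-c_2a_0})$. This is a contradiction.
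\end{proof}

\begin{prop}\label{p:unique}
For $t\ll0$, the identity of $F$ extends to an isometry from $(M_1,g_1(t))$ to $(M_2,g_2(t))$.
\end{prop}

\begin{proof}
Lemma \ref{l:slide} gives $1$-Lipschitz solutions $\Psi:M_1\to M_2$ and $\Psi':M_2\to M_1$, both with $\sigma\equiv0$. Fix $t\ll0$, and let $\Phi=\Psi'\circ\Psi$. We extend $a$ to $M_1$ by setting $a=D$ outside $\cD_t$. By \eqref{e:disp} and Lemma \ref{l:global},
\[
d(\Phi(p),p)\le Ce^{-c_2a(p)} .
\]
So $\Phi$ is proper. It has degree one, as we see near a point where $a$ is large. Hence it is onto.

Fix $o\in M_1$. We claim that
\begin{equation}\label{e:vol}
\mathrm{vol}\left(B(o,r)\cap\{a\le n\}\right)\le Cnr\qquad\text{for }r\ge1,\ n\ge D .
\end{equation}
By Lemma \ref{l:global}, it suffices to estimate the corresponding part of $\cD_t$, on which $|x|\le Cr$. The mean of $W$ over the circle of radius $\rho$ about $x$ equals $W(x)\cdot\frac1{2\pi}\int e^{\rho\cos\alpha}d\alpha\ge ce^{\rho/2}W(x)$. So a point of the plane with $0\le a\le n$ lies within distance $2n+C$ of the boundary of the convex set $\{a\ge0\}$. The inner parallel curves of this boundary are convex, so each has length at most $Cr$ in $\{|x|\le Cr\}$. This proves \eqref{e:vol}.

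Let $\chi_r$ be a cutoff function that equals $1$ on $B(o,r)$ and $0$ outside $B(o,2r)$, with Lipschitz constant $1/r$. Let $J=|\det d\Phi|\le1$. Since $\Phi$ is onto, $\int\chi_r\le\int(\chi_r\circ\Phi)J$. Therefore, for large $r$,
\begin{equation}\label{e:deficit}
\int(\chi_r\circ\Phi)(1-J)\le\int(\chi_r\circ\Phi-\chi_r)\le\frac1r\int_{B(o,3r)\setminus B(o,r/2)}d(\Phi(p),p).
\end{equation}
The right side is bounded, by \eqref{e:vol}. So $\int(1-J)<\infty$ at every time $t\ll0$.

Take any sequence of points that go to infinity in space with $a$ bounded, and pass to limits of the two flows and the two maps. In the limit $J\equiv1$ at all times. So the limit maps are local isometries at all times. They are then harmonic, and hence independent of $t$. Letting $t\to-\infty$ in \eqref{e:disp} shows that they are the identity on $F$, so the limit of $\Phi$ is the identity.

Thus $d(\Phi(p),p)\to0$ as $p\to\infty$. With \eqref{e:vol}, this shows that the right side of \eqref{e:deficit} tends to $0$. So $J\equiv1$ on $M_1$. As before, $\Psi$ is a local isometry, independent of $t$, and the identity on $F$. It is an isometry because $M_2$ is simply connected.
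\end{proof}

\section{Existence and classification}\label{s:proof}

In this section we prove Theorems \ref{t:family} and \ref{t:main} and the corollaries.

\begin{proof}[Proof of Theorem \ref{t:family}]
The necessity of the support condition, the curvature bound and the uniqueness are given by Lemma \ref{l:global} and Proposition \ref{p:unique}.

Let $\mu$ be supported in a closed semicircle. Choose measures $\mu_j\to\mu$ weakly, each with finitely many atoms, at least two, in an open semicircle. Then $\psi_j\to\psi$ locally smoothly. Let $g_j$ be the model flow of $\mu_j$, starting at a time $t_{0,j}\le-j$. We take $t_{0,j}$ so negative that \eqref{e:lower} holds for $|x|\le j$, and that the term $o(1)$ in Proposition \ref{p:heat} is at most $1/j$ for $|x_1|\le j$.

Fix $T$ with $a(0,T)$ large. By \eqref{e:lower}, Lemma \ref{l:flat} and (F2), a subsequence converges to a complete non-compact ancient flow on $(-\infty,T]$, with $\partial_tR\ge0$. The embeddings of $F$ converge, and the limit satisfies (a).

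The proof of (b) in Proposition \ref{p:type} uses only Lemmas \ref{l:flat}--\ref{l:law}, \eqref{e:W} and \eqref{e:lower}. Their constants do not depend on the flow. So for any $(x_i,t_i)$ as in (b), that proof applies to the flows $g_{j(i)}$, if $j(i)\to\infty$ sufficiently fast. Hence the limit satisfies (b). In particular it is not flat, so it is simply connected by Lemma \ref{l:limits}(2). It is therefore of type $\mu$.

It remains to decide when two of the flows are isometric. A Euclidean motion of $x$ and a translation of $t$ change $\mu$ into a measure $O_*(e^{\lambda+z\cdot\om}\mu)$, and all these measures arise. So uniqueness gives the ``if'' part.

Conversely, suppose one flow is of types $\mu$ and $\mu'$, possibly after a rescaling and a time translation. The two copies of $F$ intersect, by the proof of Lemma \ref{l:global}(1). Both are connected, and complete in the metric $\lim_{t\to-\infty}g(t)$. So they coincide. Hence there is no rescaling, and after a Euclidean motion we may assume that the two identifications are the same.

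Suppose $|x_i|\to\infty$ and $\psi(x_i)\ge|x_i|-10\log|x_i|$. Then $|\nabla\psi(x_i)|\to1$ by convexity. Put $t_i=-\psi(x_i)/2$. By (b),
\[
|\partial_\theta|^2_{g(t_i+t)}(x_i)\to(1+e^{4t})^{-1}.
\]
So (a) for $\mu'$ gives $\psi'(x_i)\ge\psi(x_i)-C$, and hence $|\nabla\psi'(x_i)|\to1$. Now (b) for $\mu'$, and the monotonicity of $|\partial_\theta|$ in time, give $\psi'(x_i)-\psi(x_i)\to0$. The same holds with $\mu$ and $\mu'$ exchanged. This proves \eqref{e:same}, so $\mu=\mu'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose the curvature is not positive. By (F1) and the classification in dimension 2, the flow is the product of $\R$ with the round sphere, the cigar, or the King--Rosenau solution
\[
\frac{\sinh(-4t)}{\cosh2\xi+\cosh4t}\,(d\xi^2+d\theta^2).
\]
By inspection, the last two products are of types $\delta_\om$ and $\delta_\om+\delta_{-\om}$.

Now suppose the flow is admissible. If it is $\kappa$-non-collapsed on all scales for some $\kappa>0$, then it is the Bryant soliton \cite{Bre}. Otherwise, by Propositions \ref{p:chart} and \ref{p:type}, it is of type $\mu$ after a rescaling. By Theorem \ref{t:family} and forward uniqueness, it is $g_\mu$.
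\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sym}]
Composing the identification of $F$ with $\theta\mapsto\pm\theta+\theta_0$ preserves (a) and (b). By uniqueness, these maps extend to isometries of $g_\mu$. If the support of $\mu$ has at least three points, then $g_\mu$ is not one of the products above, by Theorem \ref{t:family}. So it has positive curvature.

Suppose $g_\mu$ is a steady soliton. By the proof of Theorem \ref{t:family}, translation in time by $1$ is induced by a Euclidean motion of $x$, whose linear part preserves $\operatorname{supp}\mu$. A non-empty subset of a closed semicircle has a finite symmetry group. So some power of the motion is a translation, and $e^{2n}\mu=e^{z\cdot\om}\mu$ for some $n\ge1$ and $z\in\R^2$. Thus $\operatorname{supp}\mu$ lies on the line $z\cdot\om=2n$. It consists of one point or of two non-antipodal points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:wing}]
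A non-flat 3d steady gradient soliton is non-compact. It has bounded curvature, since $\Rm\ge0$ and $R+|\nabla f|^2$ is constant. Suppose it is simply connected, and is neither the Bryant soliton nor $\R\times\cigar$. By Theorem \ref{t:main} and the previous proof, it is $g_\mu$ for a measure with two non-antipodal atoms $\om_1,\om_2$. After a translation of $x$, we have $\mu=\delta_{\om_1}+\delta_{\om_2}$. The reflection that exchanges $\om_1$ and $\om_2$ extends to an isometry, by uniqueness. This gives the $\mathbb Z_2\times O(2)$-symmetry.

The flow is invariant under a translation in $(x,t)$. So (a), (b) and Lemma \ref{l:global} show that at spatial infinity each time slice converges to $F$ or to $\R\times\cigar$. On these limits, distances between points of $\cD_t$ agree with $|x-x'|$ up to a bounded error. Hence the asymptotic cone is the sector $\{x\cdot\om_1\le0,\ x\cdot\om_2\le0\}$, whose angle is $\alpha=\pi-\measuredangle(\om_1,\om_2)$. So $\alpha$ determines $\mu$ up to a rotation, and therefore determines the soliton up to scaling. Every $\alpha\in(0,\pi)$ occurs by \cite{Lai2}.
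\end{proof}

\end{document}
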